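\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\triplet}{\mathcal{W}(p)}
\newcommand{\vac}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\md}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Scr}{Scr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

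\begin{document}

\title[Automorphisms of $C_2$-cofinite vertex algebras]{Automorphisms of $C_2$-cofinite vertex algebras: screening operators and $\Ext^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a simple, self-dual, $C_2$-cofinite vertex operator algebra of CFT type, not necessarily rational. We prove that every derivation of $V$ is a screening operator, that is, the zero mode of a weight one vector in a module containing $V$. We deduce that the Lie algebra of $\Aut(V)$ is an extension of $\Ext^2(V,V)$ by $V_1$. Thus the $PSL(2,\C)$ symmetry of the triplet algebra $\triplet$ is an instance of a general law. If $V$ is rational, it follows that all derivations are inner, that $\Aut(V)$ is reductive, and that $\Aut(V)$ is finite when $V_1=0$. Finally, we determine the derivations of all finite orbifolds of $V$, including the $ADE$ subalgebras of $\triplet$.
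\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The triplet algebras $\triplet$, $p\ge 2$, are the basic examples of $C_2$-cofinite vertex operator algebras which are not rational (see \cite{AM1}, \cite{FGST}, \cite{NT}). Adamovi\'c, Lin and Milas showed that $\Aut(\triplet)\cong PSL(2,\C)$, and used finite subgroups of this group to obtain new $C_2$-cofinite algebras \cite{ALM1}, \cite{ALM2}. These are logarithmic counterparts of the $ADE$ orbifolds of the lattice vertex algebra of type $A_1$.

There is an essential difference between the two situations. In the lattice case $PSL(2,\C)$ is generated by currents, that is, by vectors of weight one. The triplet algebra has no currents. One root vector of its Lie algebra of derivations is the screening operator $Q=e^\alpha_0$, whose current lies outside $\triplet$, and the remaining derivations require separate constructions (see \cite{ALM1}, \cite{Na}). One would like to know why such a symmetry exists, and which other algebras have one.

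For rational vertex operator algebras it has been expected since the work of C. Dong and R. Griess \cite{DG} that all derivations come from currents; see also \cite{HQ}. For irrational ones, arguments from three-dimensional gauge theory \cite{CCG}, \cite{CDGG} relate continuous symmetries to self-extensions of the vacuum module. In the case of $\triplet$, the space $\Ext^2(\triplet,\triplet)$ is indeed three-dimensional \cite{FGST}, \cite{NT}. In this paper we prove that, in general,
\begin{center}
{\em derivations modulo currents are the self-extensions of degree two of the vacuum module.}
\end{center}

We call a vertex operator algebra $V$ {\em strongly finite} if it is simple, $C_2$-cofinite, isomorphic to its contragredient module, and of CFT type. We write $\Der(V)$ for the Lie algebra of grading-preserving derivations of $V$; it is the Lie algebra of the algebraic group $\Aut(V)$. Extension groups are taken in the category $\Rep V$ of grading-restricted generalized (that is, possibly logarithmic) $V$-modules. For a vector $j$ in a $V$-module and $a\in V$, put
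\begin{equation}\label{zero-mode}
j_0a=\Res_z\, e^{zL(-1)}Y(a,-z)j .
\end{equation}

\begin{theorem}\label{main}
Let $V$ be strongly finite.
\begin{enumerate}
\item Every $D\in\Der(V)$ is a screening operator: there are a module $M\supset V$ in $\Rep V$ and a vector $j\in M$ of generalized weight one such that $Da=j_0a$ for all $a\in V$.
\item There is an $\Aut(V)$-equivariant exact sequence
$$0\longrightarrow V_1\longrightarrow \Der(V)\longrightarrow \Ext^2(V,V)\longrightarrow 0,$$
in which $u\in V_1$ is mapped to $u_0$.
\end{enumerate}
\end{theorem}

The sequence can be read in both directions. It bounds the automorphism group in terms of representation theory, and it produces a one-parameter group of automorphisms from every nonzero class in $\Ext^2(V,V)$.

\begin{theorem}\label{main-aut}
Let $V$ be strongly finite.
\begin{enumerate}
\item We have $\dim\Aut(V)=\dim V_1+\dim\Ext^2(V,V)$. In particular, $\Aut(V)$ is finite if and only if $V_1=0$ and $\Ext^2(V,V)=0$.
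\item Assume that $\Ext^2(V,V)=0$, as is the case when $V$ is rational. Then $\Aut(V)$ is reductive, and its identity component is generated by the automorphisms $e^{u_0}$, $u\in V_1$.
\end{enumerate}
\end{theorem}

For rational $V$, part (2) is the statement expected since \cite{DG}. It shows, for example, that every holomorphic $C_2$-cofinite vertex operator algebra of CFT type with $V_1=0$ has a finite automorphism group. We know of no earlier general proof of either theorem.

Our last result concerns orbifolds.

\begin{theorem}\label{main-orb}
Let $V$ be strongly finite and let $\Gamma\subset\Aut(V)$ be finite. Then restriction is an isomorphism $\Der(V)^\Gamma\cong\Der(V^\Gamma)$. In particular, for every finite $\Gamma\subset PSL(2,\C)$,
$$\Der(\triplet^\Gamma)\cong\Ext^2(\triplet^\Gamma,\triplet^\Gamma)\cong sl(2,\C)^\Gamma .$$
\end{theorem}

Let us describe the proof. In Section \ref{sec-scr} we show that screening operators modulo currents are classified by $\Ext^2(V,V)$. The main problem is then to find a current for an abstract derivation $D$. For this we insert $D$ into a trace and apply the transformation $\tau\mapsto-1/\tau$. The principle that this transformation produces a twisted sector is taken from \cite{DLM2}, where it is applied to automorphisms of finite order. Our use of the non-modularity of $E_2$ follows C. Dong and G. Mason \cite{DM2}.

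In the irrational case modular transformations lead to pseudo-traces, and $D$ cannot in general be inserted into a pseudo-trace. We get around this in Section \ref{sec-trace}. Using the recent rigidity theorem of R. McRae \cite{Mc2}, we show that every pseudo-trace function becomes an ordinary trace after it is pulled back to a projective module. Section \ref{sec-twist} then gives a linear functional twisted by $D$ to first order. In Section \ref{sec-current} we obtain $j$ by applying a translation operator to this functional.

\section{Derivations and currents}\label{sec-der}

From now on $V=\bigoplus_{n\ge0}V_n$ is strongly finite of central charge $c$, and $Y(a,z)=\sum_n a_nz^{-n-1}$. We denote by $M_{[\lambda]}$ the generalized eigenspace of $L(0)$ on $M$ with eigenvalue $\lambda$. We shall use the following known results.

\begin{enumerate}
\item[(A)] The category $\Rep V$ is equivalent to the category of finite-dimensional modules for a finite-dimensional algebra. Every finitely generated weak $V$-module belongs to $\Rep V$. For $M\in\Rep V$, the span of the vectors $a_{-2}m$, $a\in V$, $m\in M$, has finite codimension in $M$. See \cite{ABD}, \cite{Bu}, \cite{Hu2}, \cite{Mi}.

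\item[(B)] With the tensor product $\boxtimes$ of \cite{HLZ}, \cite{Hu2}, the category $\Rep V$ is rigid \cite[Theorem 4.5]{Mc2}. Hence $\boxtimes$ is exact, and $X\boxtimes M$ is projective whenever $X$ is projective \cite[Section 4.2]{EGNO}. The canonical intertwining operator $\Y_{X,M}$ of type $\binom{X\boxtimes M}{X\ M}$ is natural in $X$ and $M$, and the unit isomorphism $V\boxtimes M\cong M$ identifies $\Y_{V,M}$ with $Y_M$.

\item[(C)] If $m\in M$ and $L(-1)m=0$, then $a\mapsto a_{-1}m$ is a homomorphism $V\to M$ \cite{Li1}. Thus $\Hom(V,M)$ is the kernel of $L(-1)$ on $M$, and this kernel lies in $M_{[0]}$.
\end{enumerate}

Recall that $V_1$ is a Lie algebra with bracket $[u,v]=u_0v$. Since $V$ is self-dual, the invariant form defined by $u_1v=(u,v)\vac$ is nondegenerate. For rational $V$ the next lemma is essentially contained in \cite{DM2}.

\begin{lemma}\label{nil}
Let $\mathfrak n$ be an ideal of $V_1$ such that $u_0$ is locally nilpotent on $V$ for all $u\in\mathfrak n$. Then $\mathfrak n=0$. In particular, the map $u\mapsto u_0$ is injective on $V_1$.
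\end{lemma}

\begin{proof}
By Engel's theorem $\mathfrak n$ is nilpotent. Replacing $\mathfrak n$ by its center, we may assume that it is abelian. Let $u\in\mathfrak n$. The operators $u_n$, $n\ge0$, commute and are locally nilpotent, so
$$\Delta_t(z)=\exp\Big(t\sum_{n\ge0}(-1)^nz^{-n-1}u_n\Big)$$
maps $V$ to $V[t,z^{-1}]$. The commutator formula gives
$$e^{tu_{-1}}Y(a,z)e^{-tu_{-1}}=Y(\Delta_t(z)a,z)\quad\mbox{on } V[[t]].$$
The operators on the right therefore satisfy the Jacobi identity. They are polynomial in $t$, so we may set $t=1$. This gives a new structure of a weak $V$-module on $V$.

Let $v\in V_1$. Since $[u,[u,v]]=0$ and $(u,[u,v])=0$, we have
$$\Delta_1(z)v=v+z^{-1}[u,v]-z^{-2}(u,v)\vac .$$
Hence $\vac$ is an eigenvector of the new operator $v_1$, with eigenvalue $-(u,v)$. By (A), the weak module generated by $\vac$ lies in $\Rep V$, so $v_1$ is locally nilpotent on it. Thus $(u,v)=0$ for all $v$, and $u=0$.
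\end{proof}

\begin{lemma}\label{omega}
If $D\in\Der(V)$, then $D\omega=0$.
\end{lemma}

\begin{proof}
Let $v=D\omega\in V_2$. Then $v_1=[D,L(0)]=0$. Skew-symmetry gives $0=v_1\omega=2v-L(-1)L(1)v$, so $v=L(-1)u$ for some $u\in V_1$. Now $u_0=-v_1=0$, and $u=0$ by Lemma \ref{nil}.
\end{proof}

Thus derivations commute with all $L(n)$. Since $V$ is finitely generated, $\Aut(V)$ is a linear algebraic group \cite{DG}, and its Lie algebra is $\Der(V)$.

\section{Screening operators and $\Ext^2(V,V)$}\label{sec-scr}

Let $M\in\Rep V$. Then $V\oplus M$ is a vertex algebra in which $M$ is an ideal of square zero and $Y(j,z)a=e^{zL(-1)}Y(a,-z)j$ for $j\in M$, $a\in V$ (cf. \cite{Li1}). The operator $j_0$ in (\ref{zero-mode}) is the zero mode of $j$ in this vertex algebra, so it is a derivation. If $j\in M_{[\lambda]}$, then $j_0V_n\subset M_{[n+\lambda-1]}$. If $j\in L(-1)M$, then $j_0=0$.

We first prove a converse of the last statement for injective modules. The construction is a form of the logarithmic deformation of \cite{FFHST}, \cite{AM2}.

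\begin{lemma}\label{integrate}
Let $I\in\Rep V$ be injective, and let $j\in I_{[1]}$ satisfy $j_0V=0$. Then $j\in L(-1)I_{[0]}$.
\end{lemma}

\begin{proof}
On the vertex algebra $W=V\oplus I$ we have $j_0=0$ and $j_mj_n=0$ for all $m,n$. Put
$$\Delta(z)=1+\sum_{n\ge1}\frac{(-1)^{n-1}}{n}\,z^{-n}j_n .$$
Then $\Delta(z)\vac=\vac$, and the commutator formula gives
$$\Delta(z)Y(a,w)=Y(\Delta(z+w)a,w)\Delta(z).$$
As in \cite{Li2}, it follows that the operators $Y(\Delta(z)a,z)$, $a\in V$, define a new structure of a weak $V$-module on $W$. We denote this module by $\widetilde W$. It contains $I$ with its original action, and $\widetilde W/I\cong V$. Hence $\widetilde W\in\Rep V$.

In $\widetilde W$ the operator $L(-1)$ maps $\vac$ to
$$j'=\sum_{n\ge1}\frac{(-1)^{n-1}}{n!}L(-1)^{n-1}j_n\omega\in I_{[1]} .$$
Since $j_0\omega=0$, skew-symmetry gives $L(-1)j=\omega_0j=L(-1)j'$. By (C) we get $j=j'$. As $I$ is injective, there is a retraction $r:\widetilde W\to I$, and $j=L(-1)r(\vac)$. It remains to take the component of $r(\vac)$ in $I_{[0]}$.
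\end{proof}

Let $\Scr(V)\subset\Der(V)$ be the set of all operators $j_0|_V$, where $M\in\Rep V$ contains $V$, $j\in M_{[1]}$ and $j_0V\subset V$.

\begin{proposition}\label{scr-ext}
The set $\Scr(V)$ is a vector space, and there is an $\Aut(V)$-equivariant exact sequence
$$0\longrightarrow V_1\longrightarrow\Scr(V)\longrightarrow\Ext^2(V,V)\longrightarrow0 .$$
\end{proposition}

\begin{proof}
Choose an injective resolution $0\to V\to I^0\to I^1\to\cdots$. Put
$$B^k=L(-1)I^k_{[0]},\qquad S^k=\{j_0|_V \mid j\in I^k_{[1]}\}\subset\Hom_\C(V,I^k).$$
These form complexes, because (\ref{zero-mode}) is compatible with module homomorphisms. By (C) and Lemma \ref{integrate} we have exact sequences of complexes
$$0\to\Hom(V,I^\bullet)\to I^\bullet_{[0]}\to B^\bullet\to0,\qquad 0\to B^\bullet\to I^\bullet_{[1]}\to S^\bullet\to0 .$$
The complex $I^\bullet_{[n]}$ has cohomology $V_n$, concentrated in degree zero. The first sequence therefore gives $H^1(B^\bullet)\cong\Ext^2(V,V)$. The second gives an exact sequence
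$$V_1\to H^0(S^\bullet)\to H^1(B^\bullet)\to0,$$
whose first map is injective by Lemma \ref{nil}.

By definition, $H^0(S^\bullet)$ consists of the maps $j_0|_V$, $j\in I^0_{[1]}$, which take values in $V$. For any $M\supset V$, the inclusion $V\subset I^0$ extends to a homomorphism $M\to I^0$. Hence $H^0(S^\bullet)=\Scr(V)$. By the comparison theorem for resolutions, the resulting sequence does not depend on $I^\bullet$, so it is equivariant.
\end{proof}

\begin{remark}
{\em Up to sign, the correspondence is as follows. Given an exact sequence $0\to V\to M\to N\to V\to0$, lift $\vac$ to $e\in N_{[0]}$. Then $L(-1)e$ is the image of some $j\in M_{[1]}$, and $j_0$ is the associated screening operator.}
\end{remark}

Theorem \ref{main} is now reduced to the equality $\Scr(V)=\Der(V)$, which we prove in the next three sections.

\section{Pseudo-trace functions as traces of intertwining operators}\label{sec-trace}

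Let $R=\exp(\sum_{n\ge1}r_nL(n))$ be the operator attached to the change of coordinate $z\mapsto e^z-1$ (see \cite{Zhu}, \cite{Hu1}). On every module in $\Rep V$ it satisfies
\begin{equation}\label{R}
R\,Y(a,z)R^{-1}=Y(e^{zL(0)}Ra,e^z-1).
\end{equation}
For $a\in V$ define operators $a\md n$ by
$$Y(y^{L(0)}Ra,y)=\sum_{n\in\Z}a\md n\,y^{-n}.$$
Thus $a\md n$ lowers weights by $n$. We write $q=e^{2\pi i\tau}$ and $L=L(0)-c/24$.

Fix a projective generator $P$ of $\Rep V$, and let $A=\End(P)$. The functor $M\mapsto M_{[\lambda]}$ is exact, so it is represented by a projective module. Hence $P_{[\lambda]}$ is a projective left $A$-module. Choose $w_i\in P_{[\lambda]}$ and $A$-linear maps $w^i:P_{[\lambda]}\to A$ such that $w=\sum_iw^i(w)w_i$ for all $w$. Let $\psi$ be a symmetric linear functional on $A$, so that $\psi(ab)=\psi(ba)$. The pseudo-trace of an $A$-linear operator $T$ on $P_{[\lambda]}$ is $\tr^\psi T=\sum_i\psi(w^i(Tw_i))$. Put
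$$Z_\psi(v,\tau)=\sum_\lambda\tr^\psi_{P_{[\lambda]}}v\md0\,q^{L}\qquad(v\in V),$$
and let $\mathcal B$ be the space of all functions $Z_\psi$. Taking for $\psi$ the character of the $A$-module $\Hom(P,V)$, we see that $\mathcal B$ contains the ordinary trace function
$$\chi(v,\tau)=\tr_V v\md0\,q^L.$$

The following is Miyamoto's modular invariance theorem \cite{Mi}, in the formulation of \cite{AN}, \cite{Hu3}. That the single module $P$ yields all pseudo-trace functions is proved in \cite{GZ}.

\begin{theorem}\label{modular}
The series $Z_\psi(v,\tau)$ converge on the upper half-plane. For every $Z\in\mathcal B$, the function $Z^S$ defined by $Z^S(v,\tau)=\tau^{-n}Z(v,-1/\tau)$, $v\in V_n$, belongs to $\mathcal B$.
\end{theorem}

We now fix a projective module $X$ and a surjective homomorphism $\pi:X\to V$. For an intertwining operator $\Y$, we denote by $\Y(x,1)$ its value at $z=1$, $\log z=0$.

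\begin{proposition}\label{true-trace}
For every $Z\in\mathcal B$ there is a logarithmic intertwining operator $\Y$ of type $\binom{P}{X\ P}$ such that
$$Z(\pi x,\tau)=\tr_P\Y(Rx,1)\,q^L\qquad(x\in X).$$
\end{proposition}

\begin{proof}
The functor $\Hom(P,-)$ identifies $\Rep V$ with right $A$-modules. It identifies objects of $\Rep V$ carrying a left action of $A$ with $A$-bimodules. Let $A$ act on $X\boxtimes P$ through $P$. We claim that the bimodule $B=\Hom(P,X\boxtimes P)$ is projective.

By right exactness, $\Hom(P,M)\otimes_AB\cong\Hom(P,X\boxtimes M)$, naturally in $M$. So (B) shows that $B$ is flat as a left module, and that $S\otimes_AB$ is a projective right module for every right module $S$. For a simple right module $S$ and a simple left module $S'$ we get
$$\Tor_1^{A\otimes A^{op}}(S\otimes S',B)=H_1\big(S\otimes^{\mathbb L}_AB\otimes^{\mathbb L}_AS'\big)=0 .$$
Every simple right $A\otimes A^{op}$-module has the form $S\otimes S'$, so the claim follows.

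Let $V$ act on $P\otimes_\C A$ through the first factor, and let $A$ act by left multiplication on the second. The map $\mathrm{ev}:P\otimes A\to P$, $w\otimes a\mapsto aw$, is surjective and commutes with both actions. By the claim, there is a map $\nu:X\boxtimes P\to P\otimes A$, commuting with both actions, such that $\mathrm{ev}\circ\nu=\pi\boxtimes1$. In other words,
\begin{equation}\label{lift}
\mathrm{ev}\circ\nu\circ\Y_{X,P}(x,z)=Y_P(\pi x,z).
\end{equation}

Let $Z=Z_\psi$, and put $\Y=(1\otimes\psi)\circ\nu\circ\Y_{X,P}$. Fix $x$ and $\lambda$, and let $\eta:P_{[\lambda]}\to P_{[\lambda]}\otimes A$ be the corresponding component of $\nu\circ\Y_{X,P}(Rx,1)q^L$. Write $\eta(w_i)=\sum_kh_{ik}\otimes a_{ik}$. Since $\eta$ is $A$-linear,
$$\eta(w)=\sum_{i,k}h_{ik}\otimes w^i(w)a_{ik}.$$
Therefore
$$\tr\big((1\otimes\psi)\circ\eta\big)=\sum_{i,k}\psi\big(w^i(h_{ik})a_{ik}\big)=\sum_{i,k}\psi\big(w^i(a_{ik}h_{ik})\big)=\tr^\psi(\mathrm{ev}\circ\eta).$$
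By (\ref{lift}), $\mathrm{ev}\circ\eta$ is the operator $(\pi x)\md0\,q^L$ on $P_{[\lambda]}$. Summing over $\lambda$ completes the proof.
\end{proof}

\section{Trace functions twisted by a derivation}\label{sec-twist}

In this section and the next we fix $D\in\Der(V)$.

We normalize the Eisenstein series by
$$E_{2k}=-\frac{B_{2k}}{(2k)!}+\frac2{(2k-1)!}\sum_{n\ge1}\frac{n^{2k-1}q^n}{1-q^n}.$$
For $k\ge2$ they lie in $\mathcal M=\C[E_4,E_6]$, whereas
\begin{equation}\label{E2}
E_2(-1/\tau)=\tau^2E_2(\tau)-\frac{\tau}{2\pi i}.
\end{equation}
Let $\zeta(z)=z^{-1}-\sum_{k\ge2}E_{2k}z^{2k-1}$ and $\wp=-\zeta'$. With $y=e^z$ we have
\begin{equation}\label{xi}
\xi:=\zeta-E_2z=\frac12\,\frac{y+1}{y-1}-\sum_{n\ge1}\frac{q^n}{1-q^n}(y^n-y^{-n}).
\end{equation}
As functions of $y$, they satisfy $\wp(y)=\wp(qy)$ and $\xi(y)=\xi(qy)+1$.

Let $\mathcal E\subset\mathcal M((z))$ be the $\mathcal M$-span of $1,\wp,\wp',\wp'',\dots$. We define three $\mathcal M$-linear maps $\mu,\mu_z,\mu_\zeta:\mathcal E\otimes V\otimes X\to\mathcal M\otimes X$ by
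\begin{align*}
\mu(f\otimes a\otimes x)&=\Res_z f(z)Y(a,z)x,\\
\mu_h(f\otimes a\otimes x)&=\Res_z f(z)h(z)Y(Da,z)x\qquad(h=z,\ \zeta).
\end{align*}
All trace functions will be extended $\mathcal M$-linearly.

\begin{lemma}\label{twisted-trace}
Let $\Y$ be a logarithmic intertwining operator of type $\binom P{X\ P}$, and let $F(x)=\tr_P\Y(Rx,1)q^L$. If $\mu(\sigma)=0$, then
$$F(\mu_\zeta\sigma)=E_2\,F(\mu_z\sigma)$$
as formal series in $q$ and $\log q$.
\end{lemma}

\begin{proof}
Let $\eps^2=0$. The operators $Y(a+\eps Da,z)$ make $P\oplus\eps P$ a self-extension of $P$. It splits, since $P$ is projective. Hence there is an operator $D_P$ on $P$ with $[D_P,Y(a,z)]=Y(Da,z)$. By Lemma \ref{omega}, $D_P$ commutes with $L(0)$ and $D$ commutes with $R$. So $[D_P,a\md n]=(Da)\md n$. For $\Theta=1$ or $\Theta=D_P$ put
$$F_\Theta(x)=\tr_P\Theta\,\Y(Rx,1)q^L.$$

Let $g\in\C[y^{\pm1},(y-1)^{-1}]$. Write $\sum g_n^+y^n$ and $\sum g_n^-y^n$ for its expansions in $|y|>1$ and $|y|<1$. The Jacobi identity and (\ref{R}) give
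$$\Y\big(R\Res_z g(e^z)Y(a,z)x,1\big)=\sum_ng_n^+\,a\md n\,\Y(Rx,1)-\sum_ng_n^-\,\Y(Rx,1)\,a\md n .$$
Using $a\md nq^L=q^nq^La\md n$ and the cyclicity of the trace, we obtain
\begin{equation}\label{cyclic}
F_\Theta\big(\Res_z g\,Y(a,z)x\big)=\sum_n\tr_P\big(g_n^+\,\Theta\,a\md n-q^ng_n^-\,a\md n\,\Theta\big)\Y(Rx,1)q^L .
\end{equation}

Now let $f\in\mathcal E$. By (\ref{xi}), both $f$ and $f\xi$ are power series in $q$ with coefficients in $\C[y^{\pm1},(y-1)^{-1}]$. The weights of $P$ are bounded below, so (\ref{cyclic}) extends to such series, and each power of $q$ receives finitely many contributions. The two expansions are now those in the annuli $1<|y|<|q|^{-1}$ and $|q|<|y|<1$. The periodicity properties of $\wp$ and $\xi$ give
$$f_n^+=q^nf_n^-,\qquad (f\xi)_n^+=q^n(f\xi)_n^-+f_n^+ .$$
Hence (\ref{cyclic}) yields
$$F_{D_P}\big(\Res_z f\,Y(a,z)x\big)=\sum_nf_n^+\tr_P(Da)\md n\,\Y(Rx,1)q^L=F\big(\Res_z f\xi\,Y(Da,z)x\big).$$
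Thus $F_{D_P}(\mu\sigma)=F(\mu_\zeta\sigma)-E_2F(\mu_z\sigma)$ for all $\sigma$, and the lemma follows.
\end{proof}

\begin{proposition}\label{vanish}
If $\mu(\sigma)=0$, then $Z(\pi\mu_z\sigma,\tau)=0$ for all $Z\in\mathcal B$.
\end{proposition}

\begin{proof}
Give $E_{2k}$ weight $2k$ and $z$ weight $-1$, and grade $X$ by generalized weights. Then $\mu$, $\mu_z$ and $\mu_\zeta$ are homogeneous of degrees $-1$, $-2$ and $0$. So we may assume that $\sigma$ is homogeneous. Then $v=\pi\mu_z\sigma$ and $v'=\pi\mu_\zeta\sigma$ are elements of $\mathcal M\otimes V$ of weights $n$ and $n+2$. We may assume that $n\in\Z$, since otherwise $v=0$.

By Proposition \ref{true-trace} and Lemma \ref{twisted-trace},
\begin{equation}\label{quasi}
Z(v',\tau)=E_2(\tau)Z(v,\tau)\quad\mbox{for all } Z\in\mathcal B .
\end{equation}
Since $E_4$ and $E_6$ are modular, the formula for $Z^S$ in Theorem \ref{modular} holds for all homogeneous elements of $\mathcal M\otimes V$. Applying (\ref{quasi}) to $Z^S$, we get
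$$Z(v',-1/\tau)=\tau^2E_2(\tau)Z(v,-1/\tau).$$
On the other hand, (\ref{quasi}) for $Z$ at the point $-1/\tau$ reads
$$Z(v',-1/\tau)=E_2(-1/\tau)Z(v,-1/\tau).$$
Now (\ref{E2}) shows that $Z(v,-1/\tau)=0$.
\end{proof}

We next pass from the torus to the sphere. Let $X^*$ be the full linear dual of $X$. We regard elements of $X^*[\eps]$, $\eps^2=0$, as $\C[\eps]$-linear functionals on $X[\eps]$. Define $u^0\in X^*$ by requiring that $u^0(x)\vac$ be the component of $\pi x$ in $V_0$.

\begin{proposition}\label{functional}
There exist $u^1\in X^*$ and $m\ge1$ such that $u=u^0+\eps u^1$ satisfies
\begin{equation}\label{tame-u}
u\Big(\Res_w\frac{(1+w)^{k+m-1}}{w^n}\,Y\big(a+\eps\log(1+w)Da,w\big)x\Big)=0
\end{equation}
for all $k\ge0$, $a\in V_k$, $x\in X$ and $n\ge2m$.
\end{proposition}

\begin{proof}
Define $\Psi^0:\mathcal M\otimes X\to\C[[q]]$ by $\Psi^0(x)=q^{c/24}\chi(\pi x,\tau)$. By Proposition \ref{vanish}, the rule
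$$\Psi^1(\mu\sigma)=-\Psi^0(\mu_z\sigma)$$
gives a well-defined $\mathcal M$-linear map from the image of $\mu$ to $\C[[q]]$. The field $\C((q))$ is a vector space over the fraction field of $\mathcal M$, so it is an injective $\mathcal M$-module. Hence $\Psi^1$ extends to an $\mathcal M$-linear map $\mathcal M\otimes X\to\C((q))$.

The element $\mu(\wp\otimes a\otimes x)$ equals $a_{-2}x$ plus an $\mathcal M$-linear combination of vectors of lower weight. By (A) and induction on the weight, the cokernel of $\mu$ is a finitely generated $\mathcal M$-module. So there is $m\ge1$ such that all values of $\Psi^1$ lie in $q^{1-m}\C[[q]]$.

Extend $\Psi=\Psi^0+\eps\Psi^1$ linearly over $\C[[q]][\eps]$. By construction,
\begin{equation}\label{ward}
\Psi\big(\Res_z f(z)\,Y(a+\eps zDa,z)x\big)=0
\end{equation}
for all $f$ in the $\C[[q]]$-span of $\mathcal E$.

Let $n\ge2m$ and $g=y^m/(y-1)^n$, where $y=e^z$. The only pole of $g$ is at $y=1$, and $g$ vanishes to order at least $m$ at $0$ and $\infty$. The rational functions whose only pole is at $1$ and which vanish at $0$ and $\infty$ are spanned by the $z$-derivatives of $\kappa=y/(y-1)^2$. So $g=s(\partial_z)\kappa$ for a polynomial $s$. The expansions of $\kappa$ at $0$ and $\infty$ are $\sum_{l\ge1}ly^{\pm l}$, and therefore $s(\pm l)=0$ for $1\le l<m$. Differentiating (\ref{xi}), we find
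$$\wp+E_2=\kappa+\sum_{l\ge1}\frac{lq^l}{1-q^l}(y^l+y^{-l}).$$
It follows that $s(\partial_z)(\wp+E_2)\equiv g \pmod{q^m}$.

For $x\in X$, let $\varphi(x)$ be the coefficient of $q^0$ in $\Psi(x)$. Take $f=s(\partial_z)(\wp+E_2)$ in (\ref{ward}). The values of $\Psi$ lie in $q^{1-m}\C[[q]][\eps]$, so $f-g$ does not contribute to the coefficient of $q^0$. We get
$$\varphi\big(\Res_z g(e^z)\,Y(a+\eps zDa,z)x\big)=0\qquad(a\in V,\ x\in X).$$
Put $u=\varphi\circ R^{-1}$. By (\ref{R}) and the substitution $w=e^z-1$, the last identity becomes (\ref{tame-u}). Finally, modulo $\eps$ the number $\varphi(x)$ is the trace of $(\pi x)\md0$ on $V_0$, which equals $u^0(Rx)$. Hence $u\equiv u^0\pmod\eps$.
\end{proof}

\section{Construction of the screening current}\label{sec-current}

For $a\in V$ and $\alpha\in X^*$ define $Y^*(a,z)\alpha\in X^*[[z,z^{-1}]]$ by
$$\big(Y^*(a,z)\alpha\big)(x)=\alpha\big(Y(e^{zL(1)}(-z^{-2})^{L(0)}a,z^{-1})x\big)\in\C((z^{-1})).$$
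These operators satisfy the commutator formula and the $L(-1)$-derivative property, and they can be multiplied by elements of $\C((z^{-1}))$. Put
$$\ell(z)=\log(1+z^{-1})\in\C[[z^{-1}]],\qquad Y^\eps(a,z)=Y^*(a,z)+\eps\,\ell(z)Y^*(Da,z).$$

Let $\mathcal T$ be the space of all $\alpha\in X^*[\eps]$ with the following property: for every $a\in V$ there is $k\ge0$ such that $(1+z)^kY^\eps(a,z)\alpha$ contains only finitely many negative powers of $z$. For $\alpha\in\mathcal T$ and such $k$ define
$$Y^R(a,z)\alpha=(1+z)^{-k}\big((1+z)^kY^\eps(a,z)\alpha\big)\in X^*[\eps]((z)),$$
where $(1+z)^{-k}$ is expanded in nonnegative powers of $z$. This does not depend on $k$.

The same definitions with $\eps=0$ give a subspace $\mathcal D\subset X^*$ with operators $Y^R(a,z)$. By a theorem of H. Li \cite{Li3}, $(\mathcal D,Y^R)$ is a weak $V$-module. In his notation it is $\mathcal D_{P(-1)}(X)$ with the right action. We have $\mathcal T\cap\eps X^*=\eps\mathcal D$. The maps $\mathcal D\to\mathcal T\to\mathcal D$, given by multiplication by $\eps$ and reduction modulo $\eps$, commute with $Y^R$.

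Since $V$ is self-dual, the transpose of $\pi$ gives an embedding of $V$-modules
$$\iota:V\cong V'\longrightarrow X'\subset\mathcal D,\qquad\iota(\vac)=u^0.$$

\begin{lemma}\label{T}
The space $\mathcal T$ contains the functional $u$ of Proposition \ref{functional}, and it is stable under the coefficients of all $Y^R(a,z)$. The operator $T=\Res_zY^R(\omega,z)$ on $\mathcal T$ satisfies
\begin{equation}\label{translation}
[T,Y^R(a,z)]=\partial_zY^R(a,z)+\frac{\eps}{z(1+z)}\,Y^R(Da,z).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{tame-u}), for $a\in V_k$ the series
$$(1+w)^{k+m-1}\,u\big(Y(a+\eps\log(1+w)Da,w)x\big)$$
is a Laurent polynomial in $w$ of degree at most $2m-2$, for every $x$. Put $w=z^{-1}$ and recall that $D$ commutes with $L(0)$ and $L(1)$. This shows that $u\in\mathcal T$.

For $b\in V$ and $g\in\C[z^{\pm1}]$ let $b_g=\Res_zg(z)Y^\eps(b,z)$. The commutator formula and the derivation property of $D$ give
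\begin{equation}\label{comm}
[b_g,Y^\eps(a,z)]=\sum_{i\ge0}\frac{g^{(i)}}{i!}\,Y^\eps(b_ia,z)+\eps\sum_{i\ge0}\frac{(g\ell)^{(i)}-g^{(i)}\ell}{i!}\,Y^\eps\big((Db)_ia,z\big).
\end{equation}
Both sums are finite. Since $\ell'=-1/(z(1+z))$, their coefficients lie in $\C[z^{\pm1},(1+z)^{-1}]$. Hence $b_g\mathcal T\subset\mathcal T$. Each coefficient of $Y^R(b,z)\alpha$ has the form $b_g\alpha$, so $\mathcal T$ is stable under $Y^R$.

The derivative property of $Y^*$ gives
\begin{equation}\label{deriv}
Y^\eps(L(-1)a,z)=\partial_zY^\eps(a,z)+\frac\eps{z(1+z)}\,Y^\eps(Da,z).
\end{equation}
Identities (\ref{comm}) and (\ref{deriv}) remain true on $\mathcal T$ with $Y^R$ in place of $Y^\eps$, if the rational coefficients are expanded at $z=0$. Indeed, on a given $\alpha\in\mathcal T$ the two versions agree after multiplication by a high power of $1+z$, and $1+z$ is invertible in $\C[[z]]$.

It remains to show that $[T,Y^R(a,z)]=Y^R(L(-1)a,z)$. Choose polynomials $g_k$ with $g_k\equiv1\pmod{z^k}$ and $g_k\equiv0\pmod{(1+z)^k}$. For each $\alpha\in\mathcal T$ we have $\omega_{g_k}\alpha=T\alpha$ for all large $k$. Since $D\omega=0$, formula (\ref{comm}) gives
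$$[\omega_{g_k},Y^R(a,z)]\alpha=\sum_{i\ge0}\frac{g_k^{(i)}}{i!}\,Y^R(L(i-1)a,z)\alpha .$$
Comparing the coefficients of a fixed power of $z$ for large $k$, we obtain the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Modulo $\eps$ we have $Tu\equiv L(-1)\iota(\vac)=0$. Hence
$$Tu=\eps j\quad\mbox{for some } j\in\mathcal D .$$
Apply (\ref{translation}) to $u$. This gives
$$\eps\,Y^R(a,z)j=(T-\partial_z)Y^R(a,z)u-\frac\eps{z(1+z)}\,Y^R(Da,z)\iota(\vac).$$
Now apply $e^{-zT}$ and take the residue. The first term on the right becomes the total derivative $-\partial_z\big(e^{-zT}Y^R(a,z)u\big)$, whose residue is zero. In the second term $e^{-zL(-1)}Y^R(Da,z)\iota(\vac)=\iota(Da)$. Therefore, in the weak module $\mathcal D$,
$$\Res_z\,e^{-zL(-1)}Y^R(a,z)j=-\iota(Da).$$
Replacing $z$ by $-z$ and comparing with (\ref{zero-mode}), we conclude that
$$j_0a=\iota(Da)\qquad(a\in V).$$

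Let $M\subset\mathcal D$ be the submodule generated by $\iota(\vac)$ and $j$. By (A) it lies in $\Rep V$. Since $D$ preserves weights, the last identity also holds for the component of $j$ in $M_{[1]}$. Thus $D\in\Scr(V)$, which proves (1). Assertion (2) follows from (1) and Proposition \ref{scr-ext}.
\end{proof}

\section{Automorphism groups and the $ADE$ subalgebras of $\triplet$}

\begin{proof}[Proof of Theorem \ref{main-aut}]
The algebraic group $\Aut(V)$ has Lie algebra $\Der(V)$, so (1) follows from Theorem \ref{main}(2). If $\Ext^2(V,V)=0$, this Lie algebra is $\{u_0\mid u\in V_1\}$, and the identity component is generated by the $e^{u_0}$. The Lie algebra of the unipotent radical is then an ideal of $V_1$ acting nilpotently on every $V_n$. It is zero by Lemma \ref{nil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-orb}]
The algebra $V^\Gamma$ is simple \cite{DM1}, of CFT type and self-dual. It is $C_2$-cofinite by a theorem of A. Riesen \cite{Ri}, so it is strongly finite. By \cite{Mc1}, induction identifies $\Rep V^\Gamma$ with the category of $\Gamma$-equivariant objects in the direct sum of the categories of $g$-twisted $V$-modules, $g\in\Gamma$. It maps $V^\Gamma$ to $V$. Hence
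$$\Ext^2_{V^\Gamma}(V^\Gamma,V^\Gamma)\cong\Ext^2_V(V,V)^\Gamma .$$
Theorem \ref{main}(2), applied to $V$ and to $V^\Gamma$, now gives $\dim\Der(V^\Gamma)=\dim\Der(V)^\Gamma$.

It remains to see that restriction is injective. By \cite{DLM1}, $V$ is a finite direct sum of pairwise inequivalent irreducible modules for the commuting actions of $\Gamma$ and $V^\Gamma$. So if $D\in\Der(V)^\Gamma$ vanishes on $V^\Gamma$, then $D$ is diagonalizable with finitely many eigenvalues. If $Da=da$ and $a\ne0$, then $Y(a,z)a\ne0$ by simplicity, so $2d$ is also an eigenvalue. Thus all eigenvalues are zero, and $D=0$.

The algebra $\triplet$ is strongly finite with $\triplet_1=0$ \cite{AM1}, and $\Der(\triplet)\cong sl(2,\C)$ \cite{ALM1}. This gives the last assertion.
\end{proof}

For $V=\triplet^\Gamma$ we obtain the following table. The last row agrees with the isomorphism $\Aut(\triplet^{D_2})\cong S_3$ stated in \cite{ALM2}.

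\vskip 3mm
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$\Gamma$ & $\dim\Ext^2(V,V)$ & identity component of $\Aut(V)$\\ \hline
trivial & $3$ & $PSL(2,\C)$\\ \hline
nontrivial cyclic & $1$ & $\C^\times$\\ \hline
$D_m$ ($m\ge2$), tetrahedral, octahedral, icosahedral & $0$ & trivial\\ \hline
\end{tabular}
\end{center}
\vskip 3mm

Theorem \ref{main} makes $\Ext^2(V,V)$ a Lie algebra, but we have not determined its structure in general. We also have no proof of the analogous statement in the next cohomological degree. We expect the following.

\begin{conjecture}
Let $V$ be strongly finite.
\begin{enumerate}
\item The group $\Aut(V)$ is reductive.
\item The first-order deformations of the graded vertex algebra $V$ are classified by $\Ext^3(V,V)$.
\end{enumerate}
\end{conjecture}

\begin{thebibliography}{FFHST}

\bibitem[ABD]{ABD} T. Abe, G. Buhl and C. Dong, Rationality, regularity, and $C_2$-cofiniteness, {\em Trans. Amer. Math. Soc.} {\bf 356} (2004).

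\bibitem[ALM1]{ALM1} D. Adamovi\'c, X. Lin and A. Milas, ADE subalgebras of the triplet vertex algebra $\mathcal W(p)$: $A$-series, {\em Commun. Contemp. Math.} {\bf 15} (2013).

\bibitem[ALM2]{ALM2} D. Adamovi\'c, X. Lin and A. Milas, ADE subalgebras of the triplet vertex algebra $\mathcal W(p)$: $D$-series, {\em Internat. J. Math.} {\bf 25} (2014), 1450001; arXiv:1304.5711.

\bibitem[AM1]{AM1} D. Adamovi\'c and A. Milas, On the triplet vertex algebra $\mathcal W(p)$, {\em Adv. Math.} {\bf 217} (2008), 2664--2699.

\bibitem[AM2]{AM2} D. Adamovi\'c and A. Milas, Lattice construction of logarithmic modules for certain vertex algebras, {\em Selecta Math. (N.S.)} {\bf 15} (2009), 535--561.

\bibitem[AN]{AN} Y. Arike and K. Nagatomo, Some remarks on pseudo-trace functions for orbifold models associated with symplectic fermions, {\em Internat. J. Math.} {\bf 24} (2013).

\bibitem[Bu]{Bu} G. Buhl, A spanning set for VOA modules, {\em J. Algebra} {\bf 254} (2002).

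\bibitem[CCG]{CCG} K. Costello, T. Creutzig and D. Gaiotto, Higgs and Coulomb branches from vertex operator algebras, {\em J. High Energy Phys.} (2019).

\bibitem[CDGG]{CDGG} T. Creutzig, T. Dimofte, N. Garner and N. Geer, A QFT for non-semisimple TQFT, {\em Adv. Theor. Math. Phys.} {\bf 28} (2024).

\bibitem[DG]{DG} C. Dong and R. L. Griess, Jr., Automorphism groups and derivation algebras of finitely generated vertex operator algebras, {\em Michigan Math. J.} {\bf 50} (2002).

\bibitem[DLM1]{DLM1} C. Dong, H. Li and G. Mason, Compact automorphism groups of vertex operator algebras, {\em Internat. Math. Res. Notices} (1996).

\bibitem[DLM2]{DLM2} C. Dong, H. Li and G. Mason, Modular-invariance of trace functions in orbifold theory and generalized moonshine, {\em Comm. Math. Phys.} {\bf 214} (2000), 1--56.

\bibitem[DM1]{DM1} C. Dong and G. Mason, On quantum Galois theory, {\em Duke Math. J.} {\bf 86} (1997).

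\bibitem[DM2]{DM2} C. Dong and G. Mason, Rational vertex operator algebras and the effective central charge, {\em Int. Math. Res. Not.} (2004).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, {\em Tensor Categories}, Math. Surveys Monogr. {\bf 205}, Amer. Math. Soc., 2015.

\bibitem[FFHST]{FFHST} J. Fjelstad, J. Fuchs, S. Hwang, A. M. Semikhatov and I. Yu. Tipunin, Logarithmic conformal field theories via logarithmic deformations, {\em Nuclear Phys. B} {\bf 633} (2002).

\bibitem[FGST]{FGST} B. L. Feigin, A. M. Gainutdinov, A. M. Semikhatov and I. Yu. Tipunin, Kazhdan--Lusztig correspondence for the representation category of the triplet $W$-algebra in logarithmic CFT, {\em Theoret. and Math. Phys.} {\bf 148} (2006).

\bibitem[GZ]{GZ} B. Gui and H. Zhang, How are pseudo-$q$-traces related to (co)ends?, arXiv:2508.04532.

\bibitem[Hu1]{Hu1} Y.-Z. Huang, Differential equations, duality and modular invariance, {\em Commun. Contemp. Math.} {\bf 7} (2005).

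\bibitem[Hu2]{Hu2} Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, {\em J. Pure Appl. Algebra} {\bf 213} (2009).

\bibitem[Hu3]{Hu3} Y.-Z. Huang, Modular invariance of (logarithmic) intertwining operators, {\em Comm. Math. Phys.} {\bf 405} (2024).

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory for generalized modules for a conformal vertex algebra, I--VIII; Part I: arXiv:1012.4193.

\bibitem[HQ]{HQ} Y.-Z. Huang and F. Qi, The first cohomology, derivations and the reductivity of a (meromorphic open-string) vertex algebra, {\em Trans. Amer. Math. Soc.} {\bf 373} (2020).

\bibitem[Li1]{Li1} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, {\em J. Pure Appl. Algebra} {\bf 96} (1994).

\bibitem[Li2]{Li2} H. Li, The physics superselection principle in vertex operator algebra theory, {\em J. Algebra} {\bf 196} (1997).

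\bibitem[Li3]{Li3} H. Li, Regular representations of vertex operator algebras, {\em Commun. Contemp. Math.} {\bf 4} (2002).

\bibitem[Mc1]{Mc1} R. McRae, Twisted modules and $G$-equivariantization in logarithmic conformal field theory, {\em Comm. Math. Phys.} {\bf 383} (2021).

\bibitem[Mc2]{Mc2} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

\bibitem[Mi]{Mi} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, {\em Duke Math. J.} {\bf 122} (2004), 51--91.

\bibitem[Na]{Na} H. Nakano, Derivations on the triplet $W$-algebras with $\mathfrak{sl}_2$-symmetry, arXiv:2604.25729.

\bibitem[NT]{NT} K. Nagatomo and A. Tsuchiya, The triplet vertex operator algebra $W(p)$ and the restricted quantum group at root of unity, arXiv:0902.4607.

\bibitem[Ri]{Ri} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

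\bibitem[Zhu]{Zhu} Y. Zhu, Modular invariance of characters of vertex operator algebras, {\em J. Amer. Math. Soc.} {\bf 9} (1996).

\end{thebibliography}

\end{document}
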